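\documentclass[hidelinks,onefignum,onetabnum]{siamart250106}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}{Problem}
\crefname{problem}{Problem}{Problems}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathsf{C}}
\newcommand{\cm}{\mathsf{c}}
\newcommand{\sm}{\mathsf{s}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\headers{Uniqueness for planar Coulomb friction}{}
\title{Uniqueness for the planar Signorini problem with small Coulomb friction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Signorini problem with Coulomb friction is the standard model for an elastic body pressed against a rough rigid foundation. Existence for small friction coefficients goes back to 1980, and large coefficients can produce several solutions. Whether small friction forces uniqueness is a long-standing question. We answer it affirmatively in two dimensions, for bodies that are smooth near the contact arc and clamped away from it. The material may be anisotropic and heterogeneous, and the friction coefficient need only be measurable. The threshold is independent of the load and the gap, and nothing is assumed about the solutions. We also obtain Lipschitz dependence on the data. The proof treats the difference of two solutions as the error of a primal-dual active set step in function space. We (i) show that the multipliers of every weak solution lie in $L^q$ for $q<4/3$, (ii) construct a holomorphic solution of the adjoint step that stays in a thin sector however irregular the active sets are, and (iii) use it as a weight in an energy identity from which the work of friction cancels.
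\end{abstract}

\section{Introduction}
\label{sec:introduction}

Unilateral contact with dry friction occurs throughout structural mechanics and geophysics. The classical static model, formulated by Duvaut and Lions \cite{duvaut1972}, couples linear elasticity with the boundary conditions
\begin{align}
u_n\le\varphi,\quad p\ge0,\quad p\,(u_n-\varphi)=0,\qquad |\lambda|\le Fp,\quad \lambda u_t=Fp\,|u_t|.
\label{eq:coulomb}
\end{align}
Here $u_n$ and $u_t$ are the normal and tangential displacements, $\varphi$ is the gap, and $F$ is the friction coefficient. The contact pressure $p$ and the friction force $\lambda$ are Lagrange multipliers (cf.~\Cref{sec:problem}).

Existence for small $F$ was first proved by Ne\v{c}as, Jaru\v{s}ek, and Haslinger \cite{necas1980} for a strip, and later for general bodies \cite{eck1998,eck2005}. In two dimensions, Ballard and Iurlano \cite{ballard2023} removed the smallness condition for isotropic materials. Uniqueness is much less understood, and well-posedness of the model is still described as unproved in \cite{burman2026}. The obstruction is easy to state. Two solutions $u^\pm$ satisfy
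\begin{align}
a(u^+-u^-,u^+-u^-)\le-\big\langle F(p^+-p^-),\,|u_t^+|-|u_t^-|\big\rangle,
\label{eq:naive}
\end{align}
where $a$ is the elastic energy form. The map $v\mapsto|v|$ is not Lipschitz on $H^{1/2}$, so the trace theorem does not allow the right-hand side to be absorbed, however small $F$ is. The closest earlier results are of three kinds:
\begin{itemize}
\item \textbf{Mesh-dependent thresholds.} Finite element discretizations have a unique solution if $F\le Ch^{1/2}$, where $h$ is the mesh size \cite{haslinger1983}. Regularization improves the dependence on $h$ \cite{hild2002}, but these bounds vanish in the continuum limit.
\item \textbf{Conditional uniqueness.} Renard \cite{renard2006} proved that a solution is unique if $\lambda=Fp\,\xi$, where the direction $\xi$ is a multiplier of $H^{1/2}$ and $F$ is small relative to its multiplier norm. This is a hypothesis on the unknown solution, and the threshold depends on that solution. There are also uniqueness results for steady sliding on a half-plane, where the slip direction is prescribed \cite{ballard2021}.
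\item \textbf{Non-uniqueness.} Hild \cite{hild2003,hild2004} constructed multiple solutions for particular planar bodies with large $F$.
\end{itemize}

We prove unconditional uniqueness in the plane. Our argument has a parallel in the analysis of primal-dual active set strategies (PDAS) by Papadopoulos and Hinterm\"uller \cite{papadopoulos2026}, who do not consider friction. They freeze the active set, derive an exact energy identity for the error of the resulting linear step, and ask whether it survives in function space \cite[Sec.~5 and 7]{papadopoulos2026}. The answer is decided by the multiplier. For a planar constraint of codimension one it is an $L^q$ function, so the active sets have a pointwise meaning and the identity persists. Integrability of the multipliers also matters for \cref{eq:coulomb}, where our proof has two main ingredients.

\smallskip
\noindent\textbf{The multipliers are functions.} A priori, $p$ and $\lambda$ are measures and the contact set is arbitrary, so the crack-tip expansions used in \cite{papadopoulos2026} are unavailable. In \cref{th:regularity} we nevertheless show that $p,\lambda\in L^q$ for all $q<4/3$. The argument is related to the shift technique of \cite{necas1980,eck2005}. It applies to every weak solution and holds up to the ends of the contact arc.

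\smallskip
\noindent\textbf{The adjoint step restores the energy identity.} With friction the frozen step is not symmetric, which is the source of the bad term in \cref{eq:naive}. We remove that term by weighting the energy with a solution of the adjoint step. Positive adjoint solutions are a familiar tool for scalar equations in nondivergence form \cite{fabes1984,evans2010}, and our weight is a relative of the canonical function of a Riemann--Hilbert problem \cite{muskhelishvili1953,ballard2021}. Elasticity has no maximum principle to supply positivity. In its place, \cref{lem:adjoint} provides a sector bound and a Hardy inequality that are uniform over all active sets.

\smallskip
\Cref{sec:problem} states the problem and the main result, \cref{th:main}. \Cref{sec:regularity} treats the multipliers, and \Cref{sec:frozen} reduces uniqueness to an estimate for frozen active sets. The weight is built in \Cref{sec:adjoint} and the proof is completed in \Cref{sec:energy}. \Cref{sec:conclusions} discusses the limits of the method. The appendix contains a short existence proof under our hypotheses. \Cref{tab:summary} compares the available uniqueness results.

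\begin{table}[h!]
\renewcommand{\arraystretch}{1.1}
\centering\small
\begin{tabular}{|l|l|l|}
\hline
Result & Hypothesis on the solution & Threshold also depends on\\ \hline
Discrete problem \cite{haslinger1983} & None & The mesh size\\
Continuous problem \cite{renard2006} & $\xi$ is a multiplier of $H^{1/2}$ & The solution\\
\Cref{th:main} (planar) & None & Nothing further\\ \hline
\end{tabular}
\caption{Uniqueness for small Coulomb friction. Every threshold depends on the geometry and the material.}
\label{tab:summary}
\end{table}

\section{Problem formulation}
\label{sec:problem}

Let $\Omega\subset\R^2$ be a bounded connected Lipschitz domain, clamped on a nonempty relatively open set $\Gamma_D\subset\partial\Omega$. The contact boundary $\Gamma_C\subset\partial\Omega\setminus\overline{\Gamma_D}$ is a compact arc with two endpoints. The elasticity tensor $\CC=(\CC_{ijkl})$ is bounded and measurable, has the major and minor symmetries, and is uniformly positive definite on symmetric matrices. We assume that $\partial\Omega$ and $\CC$ are $C^\infty$ in a neighbourhood of $\Gamma_C$. We call $(\Omega,\Gamma_D,\Gamma_C,\CC)$ the \emph{body}. By Korn's inequality,
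\[
a(u,w)\coloneqq\int_\Omega\CC\varepsilon(u):\varepsilon(w)\dd x
\quad\text{is coercive on}\quad
V\coloneqq\{w\in H^1(\Omega)^2:w|_{\Gamma_D}=0\}.
\]

After a dilation, arclength identifies $\Gamma_C$ with $S\coloneqq[-1,1]$. We fix a slightly larger open arc $\tilde S\subset(-2,2)$ whose closure avoids $\overline{\Gamma_D}$ and lies in the smooth region. Boundary vectors are written in the frame of the unit tangent and outward normal, $w=(w_t,w_n)$. The dual of $H^{1/2}(S)$ is the space $H^{-1/2}_S$ of elements of $H^{-1/2}(\R)$ supported in $S$. Its nonnegative elements are finite measures.

We write $\D$ for the unit disc and identify $\T=\partial\D$ with $\R/2\pi\mathbb Z$, so that $\tilde S\subset\T$. Constants $c,C>0$ depend only on the body and on the Sobolev index $s$ below, unless stated otherwise.

\subsection{The Coulomb problem}

\begin{problem}[Signorini with Coulomb friction]
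\label{prob:coulomb}
Let $f\in L^2(\Omega)^2$, $\varphi\in H^{3/2}(S)$, and $\psi\in H^{1/2}(S)$, and let $F:S\to[0,\infty)$ be a bounded Borel function. Find $u\in V$ and $p,\lambda\in H_S^{-1/2}$ such that
\begin{subequations}
\begin{align}
&a(u,w)+\langle\lambda,w_t\rangle+\langle p,w_n\rangle=(f,w)\quad\text{for all }w\in V,\label{eq:equilibrium}\\
&u_n\le\varphi\text{ on }S,\quad p\ge0,\quad\langle p,u_n-\varphi\rangle=0,\label{eq:signorini}\\
&\lambda\in\mathcal K(p),\quad\langle\lambda-\mu,u_t-\psi\rangle\ge0\quad\text{for all }\mu\in\mathcal K(p),\label{eq:friction}
\end{align}
\end{subequations}
where $\mathcal K(p)$ is the set of measures $\mu\in H^{-1/2}_S$ with $|\mu|\le Fp$.
\end{problem}

For constant $F$ and $\psi=0$ this is the usual weak form of \cref{eq:coulomb}. A general $\psi$ arises in time stepping, where it is the previous tangential displacement.

\begin{theorem}[Well-posedness for small friction]
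\label{th:main}
Fix $s\in(1/3,1/2)$. There exists $F_0>0$, depending only on the body and $s$, such that \cref{prob:coulomb} has exactly one solution for all $f,\varphi,\psi$ whenever $\sup_SF\le F_0$. The solutions for data $(f^\pm,\varphi^\pm)$, with the same $\psi$ and $F$, satisfy
\begin{align}
\begin{split}
&\|u^+-u^-\|_{H^s(S)}+\|(\lambda^+-\lambda^-,\,p^+-p^-)\|_{H^{s-1}(\R)}\\
&\qquad\le C\big(\|f^+-f^-\|_{L^2(\Omega)}+\|\varphi^+-\varphi^-\|_{H^1(S)}\big).
\end{split}
\label{eq:stability}
\end{align}
\end{theorem}

The new assertions are uniqueness and \cref{eq:stability}, which are proved at the end of \Cref{sec:energy}. Induction over the time steps gives the following consequence.

\begin{corollary}[Time stepping]
If $\sup_SF\le F_0$, then the implicit time discretization of the quasistatic problem, in which step $j$ solves \cref{prob:coulomb} with $\psi=u_t^{j-1}$, has exactly one solution for every initial displacement in $V$ and every time grid.
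\end{corollary}

\subsection{The compliance operator}

Let $u^f\in V$ solve \cref{eq:equilibrium} with $p=\lambda=0$. Local elliptic regularity gives $\|u^f\|_{H^{3/2}(S)}\le C\|f\|_{L^2(\Omega)}$. For a traction $\mathbf t\in (H^{-1/2})^2$ with compact support in $\tilde S$, let $N\mathbf t$ be the trace on $\tilde S$ of the solution $w\in V$ of $a(w,\cdot)=\langle\mathbf t,\cdot\rangle$. Then \cref{eq:equilibrium} implies
\begin{align}
(u_t,u_n)=(u^f_t,u^f_n)-N(\lambda,p)\quad\text{on }S.
\label{eq:representation}
\end{align}

Freeze $\CC$ at $x\in\tilde S$ and consider the half-plane $\{x_2<0\}$ in the local frame. The decaying solution with boundary displacement $e^{ix_1}y$, $y\in\mathbb C^2$, has traction $e^{ix_1}M(x)y$. This defines the \emph{impedance matrix} $M(x)$, which is Hermitian and positive definite. We use the following classical fact \cite[Ch.~XX]{hormander1985}, \cite{nakamura1995,tanuma2007}: the displacement-to-traction map of a smooth body is a classical elliptic pseudodifferential operator of order one, with principal symbol $M(x)$ at frequency $1$ and $\overline{M(x)}$ at frequency $-1$.

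Apply a parametrix of this map for a smooth subdomain of $\Omega$ whose boundary contains $\tilde S$ and on which $\CC$ is smooth. By pseudolocality, $N$ is a classical pseudodifferential operator of order $-1$ on $\tilde S$, with the inverse principal symbol.

We shall need that normal and tangential effects never decouple. This is a standard type of computation in the Stroh formalism \cite{tanuma2007}.

\begin{lemma}
\label{lem:impedance}
We have $\Im M_{12}(x)\ne0$ for every $x\in\tilde S$.
\end{lemma}
\begin{proof}
Let $A^{jl}$ be the matrix $(\CC_{ijkl}(x))_{i,k}$, and let $e^{ix_1}W(x_2)$ be the decaying solution with $W(0)=e_2$. Then
\[
A^{22}W''+i(A^{12}+A^{21})W'-A^{11}W=0 .
\]
Multiply by $\overline{W'}$ and take real parts. Since $A^{12}+A^{21}$ is symmetric, $A^{22}W'\cdot\overline{W'}-A^{11}W\cdot\overline W$ is constant, and by decay it is zero. Hence $A^{22}W'(0)\cdot\overline{W'(0)}=\CC_{1212}$.

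The traction is $Me_2=A^{22}W'(0)+iA^{21}e_2$, and $A^{21}e_2=A^{22}e_1$ by minor symmetry. Thus $W'(0)=(A^{22})^{-1}Me_2-ie_1$. If $M_{12}$ were real, then $Me_2$ would be real and
\[
A^{22}W'(0)\cdot\overline{W'(0)}=(A^{22})^{-1}Me_2\cdot Me_2+\CC_{1212}.
\]
This forces $Me_2=0$, a contradiction.
\end{proof}

It is convenient to close up the arc into a circle.

\begin{lemma}
\label{lem:circle}
There is a real, self-adjoint, classical elliptic pseudodifferential operator $\Lambda$ of order one on $\T$, acting on $\R^2$-valued functions, such that
\begin{enumerate}[label={\rm(\roman*)}]
\item $\langle\Lambda U,U\rangle\ge c\|U\|^2_{H^{1/2}(\T)}$;
\item $\Lambda^{-1}\mathbf t=N\mathbf t$ on $S$ for all $\mathbf t\in(H_S^{-1/2})^2$;
\item its principal symbol at frequency $1$, again denoted by $M$, is Hermitian positive definite, and $\Im M_{12}$ has one strict sign on $\T$.
\end{enumerate}
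\end{lemma}
\begin{proof}
Choose smooth real $\chi_1,\chi_2$ with $\chi_1^2+\chi_2^2=1$, $\chi_1=1$ near $S$, and $\operatorname{supp}\chi_1\subset\tilde S$. Choose a smooth map $j:\T\to\tilde S$ that is the identity on $\operatorname{supp}\chi_1$. Let $\Lambda_1$ be a real self-adjoint operator of order one with principal symbol $M\circ j$ at frequency $1$. By G\aa rding's inequality it is coercive after adding a constant. Put
\[
\tilde N\coloneqq\chi_1N\chi_1+\chi_2\Lambda_1^{-1}\chi_2 .
\]
The trace theorem gives $\langle N\chi_1\mathbf t,\chi_1\mathbf t\rangle\ge c\|\chi_1\mathbf t\|^2_{H^{-1/2}}$, and the second term obeys the analogous bound. Hence $\tilde N$ is coercive on $H^{-1/2}(\T)^2$. Its principal symbol at frequency $1$ is $(M\circ j)^{-1}$. The inverse of an invertible elliptic operator is again pseudodifferential, and $\Lambda\coloneqq\tilde N^{-1}$ has the stated properties by \cref{lem:impedance}.
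\end{proof}

\section{Regularity of the Lagrange multipliers}
\label{sec:regularity}

In this section we show that $p$ and $\lambda$ are functions. The slip law is not used, only the bound on $|\lambda|$.

Let $\alpha\coloneqq(M^{-1})_{22}>0$, and define real smooth functions $\gamma_1,\gamma_2$ by $\gamma_1-i\gamma_2=(M^{-1})_{21}/\alpha$. The operators
\[
\mathcal L\mu(x)\coloneqq-\frac1\pi\int\log|x-x'|\dd\mu(x'),\qquad\mathcal J\mu(x)\coloneqq\mu((-\infty,x))
\]
have principal symbols $1/|\xi|$ and $1/(i\xi)$. Therefore, by \cref{eq:representation}, any $(u,p,\lambda)$ satisfying \cref{eq:equilibrium} obeys
\begin{align}
g\coloneqq(u_n-\varphi)/\alpha=\rho-\mathcal L(p+\gamma_1\lambda)-\mathcal J(\gamma_2\lambda)\quad\text{on }S.
\label{eq:gap}
\end{align}
The remainder $\rho$ collects $(u_n^f-\varphi)/\alpha$ and an operator of order $-2$ applied to $(\lambda,p)$. Thus $\|\rho\|_{H^{3/2}(S)}\le C\mathcal D$, where
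\[
\mathcal D\coloneqq\|f\|_{L^2(\Omega)}+\|\varphi\|_{H^{3/2}(S)}+\|(\lambda,p)\|_{H^{-1/2}} .
\]

We use the cosine substitution $x=\cos\theta$, $\theta\in[0,\pi]$, cf.~\cite{yan1988}. For a function $y$ on $S$ write $y(\cos\theta)=\sum_{n\ge0}y_n\cos n\theta$. Measures on $S$ are transported to $[0,\pi]$ and have moments
\[
\cm_n(\mu)\coloneqq\int\cos n\theta\dd\mu,\qquad\sm_n(\mu)\coloneqq\int\sin n\theta\dd\mu .
\]
The Joukowski map and the conformal invariance of the Dirichlet integral show that $\|y\|^2_{H^{1/2}(S)}$ is equivalent to $\sum(1+n)y_n^2$. By duality, and by the chain rule, respectively,
\begin{align}
\sum_{n\ge0}\frac{\cm_n(\mu)^2}{1+n}\le C\|\mu\|^2_{H^{-1/2}},\qquad\sum_{n\ge1}n^3y_n^2\le C\|y\|^2_{H^{3/2}(S)}.
\label{eq:cosine}
\end{align}
For $n\ge1$, the cosine expansions of $\log|\cos\theta-\cos\theta'|$ and $\mathbf 1_{\{\theta<\theta'\}}$ give
\begin{align}
(\mathcal L\mu)_n=\frac{2\cm_n(\mu)}{\pi n},\qquad(\mathcal J\mu)_n=\frac{2\sm_n(\mu)}{\pi n}.
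\label{eq:coefficients}
\end{align}
Finally, for $\epsilon>0$ let $\Pi_\epsilon$ multiply $y_n$ by $e^{-\epsilon n}$. This is the Poisson operator on even functions, so it preserves signs and is a contraction on $L^2(\mathrm d\theta)$.

\begin{lemma}
\label{lem:comparison}
Let $p$ and $\mu$ be finite measures with $|\mu|\le\eta p$ for a constant $\eta>0$. Put $w_n\coloneqq(1-e^{-\epsilon n})/(\epsilon n)$ and $X_\epsilon^2\coloneqq\frac12\cm_0(p)^2+\sum_{n\ge1}w_n\cm_n(p)^2$. Then
\[
\sum_{n\ge1}w_n\cm_n(\mu)^2\le\eta^2X_\epsilon^2\quad\text{and}\quad\sum_{n\ge1}w_n\sm_n(\mu)^2\le\eta^2X_\epsilon^2 .
\]
\end{lemma}
\begin{proof}
For $t>0$ the Poisson kernel $K_t(\theta)=\frac12+\sum_{n\ge1}e^{-tn}\cos n\theta$ is positive, and
\begin{align*}
\tfrac12+\textstyle\sum_{n\ge1}e^{-tn}\cos n\theta\cos n\theta'&=\tfrac12\big(K_t(\theta-\theta')+K_t(\theta+\theta')\big),\\
\textstyle\sum_{n\ge1}e^{-tn}\sin n\theta\sin n\theta'&=\tfrac12\big(K_t(\theta-\theta')-K_t(\theta+\theta')\big).
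\end{align*}
The first kernel is therefore positive and dominates the modulus of the second. Integrating against $\mu\otimes\mu$ proves both claims with $e^{-tn}$ in place of $w_n$. Now average over $t\in(0,\epsilon)$.
\end{proof}

\begin{theorem}[Integrable multipliers]
\label{th:regularity}
Let $F_1\coloneqq\frac12(\|\gamma_1\|_{L^\infty(S)}+\|\gamma_2\|_{L^\infty(S)})^{-1}$. Suppose that $(u,p,\lambda)$ satisfies \cref{eq:equilibrium}, that $p\ge0$ and $|\lambda|\le F_1p$, and that
\begin{align}
\langle p,\,g-\Pi_\epsilon g\rangle\ge0\quad\text{for all }\epsilon>0.
\label{eq:sign}
\end{align}
Then $p=\tilde p\dd\theta$ with $\|\tilde p\|_{L^2(0,\pi)}\le C\mathcal D$, and $p,\lambda\in L^q(S)$ for all $1\le q<4/3$. The hypotheses hold for every solution of \cref{prob:coulomb} with $\sup_SF\le F_1$.
\end{theorem}
\begin{proof}
Dividing \cref{eq:sign} by $\epsilon$ gives $\sum_{n\ge1}nw_n\cm_n(p)g_n\ge0$. We insert \cref{eq:gap,eq:coefficients} and use $w_n\le1$ and \cref{eq:cosine} to obtain
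\[
\frac2\pi\sum_{n\ge1}w_n\cm_n(p)\big[\cm_n(p)+\cm_n(\gamma_1\lambda)+\sm_n(\gamma_2\lambda)\big]\le\sum_{n\ge1}n|\cm_n(p)||\rho_n|\le C\mathcal D^2 .
\]
The quantity $X_\epsilon$ is finite by \cref{eq:cosine}, because $w_n\le1/(\epsilon n)$. By \cref{lem:comparison} and the Cauchy--Schwarz inequality, the sum on the left is at least $X_\epsilon^2-\frac12\cm_0(p)^2-\frac12X_\epsilon^2$. Hence $X_\epsilon\le C\mathcal D$. Letting $\epsilon\to0$ gives $\sum\cm_n(p)^2\le C\mathcal D^2$, which is the bound on $\tilde p$.

The density of $p$ with respect to $x$ is $\tilde p/\sin\theta$. By H\"older's inequality,
\[
\int_Sp^q\dd x=\int_0^\pi\tilde p^{\,q}(\sin\theta)^{1-q}\dd\theta\le\|\tilde p\|_{L^2}^q\Big(\int_0^\pi(\sin\theta)^{-\frac{2(q-1)}{2-q}}\dd\theta\Big)^{1-q/2},
\]
and this is finite for $q<4/3$. The bound $|\lambda|\le F_1p$ gives the same for $\lambda$.

Finally, let \cref{eq:signorini} hold. Then $0\le-g\le C(\varphi-u_n)$, so $\langle p,g\rangle=0$. Since also $\Pi_\epsilon g\le0$, \cref{eq:sign} follows.
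\end{proof}

\section{Frozen active sets}
\label{sec:frozen}

A PDAS for friction splits the contact boundary into open, sticking, and slipping sets, and solves a linear problem with these sets frozen, cf.~\cite{hueber2008}. Write $U=(v,z)$ for the tangential and normal displacement and $(\tau,\sigma)$ for the traction. In the plane, the homogeneous conditions of such a step are
\begin{align}
\tau=\sigma=0\ \text{(open)},\qquad v=z=0\ \text{(stick)},\qquad z=0,\ \ \tau=\pm F\sigma\ \text{(slip)}.
\label{eq:step}
\end{align}
We keep only two consequences of \cref{eq:step}. They hold for every choice of the sets and signs.

\begin{definition}[Frozen state]
\label{def:frozen}
Let $F_*>0$. We call $U=(v,z)\in W^{1,5/4}(\T)^2$ an $F_*$-frozen state with residual $r\in L^2(\T)^2$ if $\Lambda U=(\tau,\sigma)+r$, where $\tau,\sigma\in L^{5/4}(\T)$ and
\begin{align}
\sigma z\le0\quad\text{and}\quad\tau v\le F_*|\sigma v|\quad\text{a.e.~on }\T .
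\label{eq:frozen}
\end{align}
\end{definition}

Note that $W^{1,5/4}(\T)\subset H^{1/2}(\T)\cap C(\T)$. Thanks to \cref{th:regularity}, differences of solutions of the nonlinear problem are frozen states too.

\begin{lemma}
\label{lem:difference}
Let $\sup_SF\le F_*\le F_1$, and let $(u^\pm,p^\pm,\lambda^\pm)$ solve \cref{prob:coulomb} with data $(f^\pm,\varphi^\pm,\psi)$. There is an $F_*$-frozen state with $(\tau,\sigma)=-(\lambda^+-\lambda^-,p^+-p^-)$,
\[
v=u_t^+-u_t^-,\qquad z=(u_n^+-\varphi^+)-(u_n^--\varphi^-)\quad\text{on }S,
\]
and $\|r\|_{L^2(\T)}\le C(\|f^+-f^-\|_{L^2(\Omega)}+\|\varphi^+-\varphi^-\|_{H^1(S)})$.
\end{lemma}
\begin{proof}
Apply a bounded extension operator to $u^{f^+-f^-}|_S-(0,\varphi^+-\varphi^-)$ to obtain $d\in H^1(\T)^2$. Set $U\coloneqq\Lambda^{-1}(\tau,\sigma)+d$ and $r\coloneqq\Lambda d$. By \cref{th:regularity}, $\tau,\sigma\in L^{5/4}$. Operators of order $-1$ map $L^{5/4}$ to $W^{1,5/4}$, so $U$ has the required regularity. Its values on $S$ follow from \cref{eq:representation} and \cref{lem:circle}(ii).

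Outside $S$ we have $\tau=\sigma=0$, so \cref{eq:frozen} is trivial there. On $S$, \cref{eq:signorini} gives $p^\pm(u_n^\pm-\varphi^\pm)=0$ a.e., and hence
\[
\sigma z=p^+(u_n^--\varphi^-)+p^-(u_n^+-\varphi^+)\le0 .
\]
Put $y^\pm\coloneqq u_t^\pm-\psi$. Choosing $\mu=Fp^\pm\operatorname{sign}y^\pm$ in \cref{eq:friction} shows that $\lambda^\pm y^\pm=Fp^\pm|y^\pm|$ a.e. Together with $|\lambda^\pm|\le Fp^\pm$, this gives
\[
\tau v=-(\lambda^+-\lambda^-)(y^+-y^-)\le-F(p^+-p^-)(|y^+|-|y^-|)\le F_*|\sigma v| .
\]
\end{proof}

\section{The adjoint step}
\label{sec:adjoint}

We now construct the weight. In the next lemma, $\tilde k$ is a normal stiffness that encodes the contact set, and $\tilde b$ encodes the slip directions. The estimates (i), (ii), and (iv) are uniform in both.

\begin{lemma}[Sectorial adjoint solutions]
\label{lem:adjoint}
There is an absolute constant $\delta_0\in(0,1)$ with the following property. Let $0<\delta\le\delta_0$, let $0\le\tilde k\in L^\infty(\T)$, and let $\tilde b\in C^1(\overline\D)$ with $|\tilde b|\le\delta$. Then there exist real $P,Q\in H^1(\D)\cap C(\overline\D)$ such that $P-iQ$ is holomorphic in $\D$, $P(0)=1$, and
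\begin{align}
\int_\D\nabla Q\cdot\nabla\chi+\int_\T\tilde k\,(Q+\tilde bP)\,\chi=0\quad\text{for all }\chi\in H^1(\D).
\label{eq:adjoint}
\end{align}
Moreover, with absolute constants $C$,
\begin{enumerate}[label={\rm(\roman*)}]
\item $|Q|\le\delta P$ and $P(\zeta)\ge\omega_\delta(\zeta)\coloneqq(\cos\delta)\big(\frac{1-|\zeta|}4\big)^\delta$ on $\overline\D$;
\item $\|P-1\|_{L^{12}(\T)}+\|Q\|_{L^{12}(\T)}\le C\delta$;
\item $\int_\T\tilde k\,(Q+\tilde bP)^2\le C\|\nabla\tilde b\|^2_{L^\infty(\D)}$;
\item every $z\in H^1(\D)\cap C(\overline\D)$ satisfies the Hardy inequality
\[
\int_\D z^2\,\frac{|\nabla Q|^2}{P}\le4\delta^2\Big(\int_\D P|\nabla z|^2+\int_\T\tilde kPz^2\Big).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
If $\tilde k=0$ a.e., take $(P,Q)=(1,0)$. Assume from now on that $\tilde k\ne0$.

\emph{Existence.} Let $\mathcal H$ denote harmonic conjugation, normalized by $\mathcal HQ(0)=0$. Let $|D|$ be the Fourier multiplier $|n|$, which gives the normal derivative of the harmonic extension. Consider the map
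\[
H^1(\T)\times\R\to L^2(\T),\qquad(Q,P_0)\mapsto|D|Q+\tilde k\big(Q+\tilde b\,(P_0+\mathcal HQ)\big).
\]
It is a compact perturbation of $(Q,P_0)\mapsto|D|Q$, so it is Fredholm of index one. Pick a nonzero element of its kernel, set $P\coloneqq P_0+\mathcal HQ$, and extend $P,Q$ harmonically. Then $W\coloneqq P-iQ$ is holomorphic, continuous on $\overline\D$, and not identically zero, and \cref{eq:adjoint} holds. We will repeatedly use that
\begin{align}
\nabla P\cdot\nabla Q=0\quad\text{and}\quad|\nabla P|=|\nabla Q|.
\label{eq:CR}
\end{align}

\emph{Proof of (i).} Test \cref{eq:adjoint} with $\chi=(Q-\delta|P|)_+$. Where $\chi>0$ we have $Q+\tilde bP\ge\chi$. Hence, by \cref{eq:CR},
\[
\int_{\D\cap\{\chi>0\}}|\nabla Q|^2+\int_\T\tilde k\chi^2\le0 .
\]
If the open set $\D\cap\{\chi>0\}$ were nonempty, then $W$ would be constant by analyticity. So $\chi$ would be a positive constant, contradicting $\tilde k\ne0$. Thus $Q\le\delta|P|$, and the same argument for $-W$ gives $|Q|\le\delta|P|$.

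In particular, $W(\D)$ is not a neighbourhood of $0$. Since $W\not\equiv0$, the open mapping theorem shows that $W$ has no zero in $\D$. Therefore $P$ has no zero in $\D$. We divide by $P(0)$ and obtain $P(0)=1$, $P>0$ in $\D$, and $|Q|\le\delta P$.

Now $|\arg W|\le\delta$, so $\Re W^{1/\delta}$ is a positive harmonic function. Its value at $0$ is at least $\cos1>1/2$. Harnack's inequality gives $|W(\zeta)|^{1/\delta}\ge(1-|\zeta|)/4$. Since $P\ge|W|\cos\delta$, this proves (i).

\emph{Proof of (ii).} By the M.~Riesz theorem and (i),
\[
\|P-1\|_{L^{12}(\T)}\le C\|Q\|_{L^{12}(\T)}\le C\delta\|P\|_{L^{12}(\T)} .
\]
For small $\delta_0$ this bounds $\|P\|_{L^{12}(\T)}$, and (ii) follows.

\emph{Proof of (iii).} Testing with $\chi=Q+\tilde bP$ and using \cref{eq:CR}, we find
\[
\int_\T\tilde k\,(Q+\tilde bP)^2=-\int_\D\big(|\nabla Q|^2+P\,\nabla Q\cdot\nabla\tilde b\big)\le\frac14\|\nabla\tilde b\|_{L^\infty}^2\int_\D P^2 .
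\]
The last integral is bounded by (ii).

\emph{Proof of (iv).} For $\eta>0$ test with $\chi=z^2Q/(P+\eta)$. By \cref{eq:CR} the derivative of the denominator does not contribute, so
\[
H_\eta\coloneqq\int_\D\frac{z^2|\nabla Q|^2}{P+\eta}=-\int_\D\frac{2zQ\,\nabla z\cdot\nabla Q}{P+\eta}-\int_\T\tilde k\,(Q+\tilde bP)\frac{z^2Q}{P+\eta}.
\]
By (i) and Young's inequality, the first term on the right is at most $\frac12H_\eta+2\delta^2\int_\D P|\nabla z|^2$. The second is at most $2\delta^2\int_\T\tilde kPz^2$. Rearrange and let $\eta\to0$.
\end{proof}

\section{A weighted energy identity}
\label{sec:energy}

Fix $s\in(1/3,1/2)$ and write $\|\cdot\|_s$ for the norm of $H^s(\T)^2$. This section establishes the following estimate and deduces \cref{th:main} from it.

\begin{theorem}[Uniform stability of frozen states]
\label{th:frozen}
There exist $F_2,C>0$ such that every $F_2$-frozen state $U$ with residual $r$ satisfies $\|U\|_s\le C\|r\|_{L^2(\T)}$.
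\end{theorem}

\subsection{The energy on the disc}

Hermitian positive definite matrices with a given strict sign of $\Im M_{12}$ form a convex set. We can therefore extend $M$ smoothly to $\overline\D$ while keeping \cref{lem:circle}(iii). Completing the square, we have for $x,y\in\mathbb C^2$
\begin{align}
Mx\cdot\bar y=M_{11}\,(x_1+mx_2)\overline{(y_1+my_2)}+\kappa\,x_2\bar y_2 .
\label{eq:square}
\end{align}
Here $\kappa\coloneqq\det M/M_{11}>0$ and $m=m_1+im_2\coloneqq M_{12}/M_{11}$, with $|m_2|\ge c$ on $\overline\D$.

Put $\partial\coloneqq\partial_1-i\partial_2$ and $\bar\partial\coloneqq\partial_1+i\partial_2$, so that $\bar\partial\partial=\Delta$. From now on $U$ also denotes its harmonic extension to $\D$, and we define
\[
e(U)\coloneqq M\partial U\cdot\overline{\partial U}\ge c|\nabla U|^2 .
\]
Fourier series show that
\begin{align}
\|U\|_s^2\quad\text{is equivalent to}\quad\|U\|^2_{L^2(\T)}+\int_\D(1-|\zeta|)^{1-2s}|\nabla U|^2 .
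\label{eq:Hs}
\end{align}
We also recall that $H^s(\T)$ embeds compactly in $L^4(\T)$, and that the $L^q(\D)$ norm of a harmonic function is bounded by its $L^q(\T)$ norm.

\begin{lemma}
\label{lem:bulk}
There is a bilinear form $\ell$ such that, for harmonic $U\in H^1(\D)^2$ and arbitrary $\Phi\in H^1(\D)^2$,
\begin{align}
\langle\Lambda U,\Phi|_\T\rangle=\int_\D\Re\big(M\partial U\cdot\overline{\partial\Phi}\big)+\ell(U,\Phi).
\label{eq:bulk}
\end{align}
It extends to $U\in H^s(\T)^2$ with
\begin{align}
|\ell(U,\Phi)|\le C\|U\|_s\big(\|\Phi\|_{L^3(\D)}+\|\Phi\|_{L^2(\T)}\big).
\label{eq:ell}
\end{align}
The map $U\mapsto\ell(U,U)$ is weakly sequentially continuous on $H^s(\T)^2$.
\end{lemma}
\begin{proof}
On $\T$ we have $e^{i\theta}\partial U=|D|U-iU'$. Integration by parts, first for smooth $U$ and then by density, gives
\[
\int_\D\Re\big(M\partial U\cdot\overline{\partial\Phi}\big)=\langle\Lambda_0U,\Phi|_\T\rangle-\int_\D\Re\big((\bar\partial M)\partial U\big)\cdot\Phi,
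\]
where $\Lambda_0U\coloneqq(\Re M)|D|U+(\Im M)U'$. The operators $\Lambda_0$ and $\Lambda$ have the same principal symbol, so $\Lambda-\Lambda_0$ is bounded on $L^2(\T)^2$. Thus \cref{eq:bulk} holds with
\[
\ell(U,\Phi)\coloneqq\int_\D\Re\big((\bar\partial M)\partial U\big)\cdot\Phi+\int_\T(\Lambda-\Lambda_0)U\cdot\Phi .
\]
Since $3(1-2s)<1$, H\"older's inequality and \cref{eq:Hs} give $\|\nabla U\|_{L^{3/2}(\D)}\le C\|U\|_s$. This proves \cref{eq:ell}. Weak continuity follows from \cref{eq:ell} and the compact embedding into $L^4(\T)$.
\end{proof}

\subsection{Cancelling the work of friction}

\begin{proposition}
\label{prop:weighted}
Let $\delta\coloneqq2F_*\max_{\overline\D}|m_2|$. If $F_*$ is below a threshold that depends only on the body and $s$, then every $F_*$-frozen state satisfies
\begin{align}
(1-C\delta)\int_\D\omega_\delta\,e(U)+\ell(U,U)\le C\delta\|U\|_s^2+C\|r\|_{L^2(\T)}\|U\|_s .
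\label{eq:weighted}
\end{align}
\end{proposition}
\begin{proof}
Fix $K>0$ and $b\in C^1(\overline\D)$ with $|b|\le F_*$. The constants $C$ below do not depend on $K$ or $b$.

\emph{Step 1: the test function.} On $\T$ define $k\coloneqq\min\{K,|\sigma|/|z|\}$ where $z\ne0$, and $k\coloneqq K$ where $z=0$. Since $\sigma z\le0$,
\begin{align}
kz^2\le|\sigma z|\quad\text{and}\quad|\sigma+kz|\le|\sigma|\,\mathbf 1_{\{k=K\}} .
\label{eq:k}
\end{align}
We may assume that $F_*|m_1|\le1/2$ and $\delta\le\delta_0$. Apply \cref{lem:adjoint} with
\[
\tilde k\coloneqq\frac{k\,(1-bm_1)}{\kappa},\qquad\tilde b\coloneqq\frac{b\,m_2}{1-bm_1}.
\]
Note that $|\tilde b|\le\delta$ and $ck\le\tilde k\le Ck$. Define real functions $Y,Z$ by $Y+mZ=P+iQ$, that is, $Z=Q/m_2$ and $Y=P-m_1Z$. Then
\begin{align}
R\coloneqq Z+bY=\frac{1-bm_1}{m_2}\,(Q+\tilde bP).
\label{eq:R}
\end{align}
By \cref{lem:adjoint}(i), by \cref{eq:CR}, and because $\partial(P+iQ)=0$, we have
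\begin{align}
|Y-P|+|Z|\le C\delta P,\qquad|\nabla Y|\le C(|\nabla Q|+\delta P),\qquad\partial Y+m\,\partial Z=-Z\,\partial m .
\label{eq:YZ}
\end{align}
In particular $P/2\le Y\le2P$ for small $F_*$. Our test function and weighted energy are
\[
\Phi\coloneqq(Yv,\;Zv+Yz),\qquad\mathcal E\coloneqq\int_\D Y\,e(U)+\int_\T Y|\sigma z| .
\]
The functions $Y,Z,v,z$ lie in the algebra $H^1(\D)\cap C(\overline\D)$. Hence so do the components of $\Phi$, and $\mathcal E$ is finite.

\emph{Step 2: the bulk term.} By the product rule and \cref{eq:YZ},
\begin{align*}
\partial\Phi_1+m\,\partial\Phi_2&=Y(\partial v+m\,\partial z)+mZ\,\partial v-vZ\,\partial m+mz\,\partial Y,\\
\nabla\Phi_2&=Y\nabla z+Z\nabla v+z\nabla Y+v\nabla Z .
\end{align*}
We insert these into \cref{eq:square}. The leading terms give $Ye(U)$. Among the others, only $\kappa v\nabla z\cdot\nabla Z$ contains a derivative of the weight without a factor $z$. We rewrite it as
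\[
\kappa v\,\nabla z\cdot\nabla Z=\nabla\Big(\frac{\kappa vz}{m_2}\Big)\cdot\nabla Q-z\,\nabla\Big(\frac{\kappa v}{m_2}\Big)\cdot\nabla Q+\kappa vQ\,\nabla z\cdot\nabla\frac1{m_2}.
\]
By \cref{eq:adjoint} with $\chi=\kappa vz/m_2$, and by \cref{eq:R}, the first term on the right integrates to $-\int_\T kRvz$. Consequently
\begin{align}
\int_\D\Re\big(M\partial U\cdot\overline{\partial\Phi}\big)=\int_\D Y\,e(U)-\int_\T kRvz+\mathcal R,
\label{eq:step2}
\end{align}
where, by \cref{eq:YZ},
\[
|\mathcal R|\le C\int_\D\big(\delta P|\nabla U|+|z||\nabla Q|\big)\big(|\nabla U|+|U|\big).
\]
\Cref{lem:adjoint}(iv) and \cref{eq:k} give $\int_\D z^2|\nabla Q|^2/P\le C\delta^2\mathcal E$. Moreover, $\int_\D P|\nabla U|^2\le C\mathcal E$, and $\int_\D P|U|^2\le C\|U\|_s^2$ by \cref{lem:adjoint}(ii). The Cauchy--Schwarz inequality now yields
\begin{align}
|\mathcal R|\le C\delta\big(\mathcal E+\|U\|_s^2\big).
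\label{eq:remainder}
\end{align}

\emph{Step 3: the boundary term.} Since $\Lambda U=(\tau,\sigma)+r$, $Z=R-bY$, and $\sigma z\le0$,
\[
\langle\Lambda U,\Phi|_\T\rangle=\int_\T Y(\tau-b\sigma)v+\int_\T\sigma vR-\int_\T Y|\sigma z|+\int_\T r\cdot\Phi .
\]
Comparing with \cref{eq:bulk,eq:step2}, we arrive at the weighted energy identity
\begin{align}
\mathcal E+\mathcal R+\ell(U,\Phi)=\underbrace{\int_\T Y(\tau-b\sigma)v}_{\eqqcolon I_1}+\underbrace{\int_\T(\sigma+kz)\,vR}_{\eqqcolon I_2}+\int_\T r\cdot\Phi .
\label{eq:identity}
\end{align}
By \cref{lem:adjoint}(ii), $Y-1$ and $Z$ have norm at most $C\delta$ in $L^{12}(\T)$ and in $L^{12}(\D)$. H\"older's inequality gives
\[
\|\Phi-U\|_{L^3(\D)}+\|\Phi-U\|_{L^3(\T)}\le C\delta\|U\|_{L^4(\T)}\le C\delta\|U\|_s .
\]
Hence $|\ell(U,\Phi)-\ell(U,U)|\le C\delta\|U\|_s^2$ by \cref{eq:ell}, and $\|\Phi\|_{L^2(\T)}\le C\|U\|_s$. We also have $Y\ge(1-C\delta)\omega_\delta$. Together with \cref{eq:remainder,eq:identity}, this proves \cref{eq:weighted} with $I_1+I_2$ added to its right-hand side. In that inequality only $I_1$ and $I_2$ depend on $K$ and $b$.

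\emph{Step 4: removing $I_1$ and $I_2$.} Keep $b$ fixed. By \cref{lem:adjoint}(ii)--(iii) and \cref{eq:R},
\[
\|R\|_{L^{12}(\T)}\le C\quad\text{and}\quad\|R\,\mathbf 1_{\{k=K\}}\|^2_{L^2(\T)}\le CK^{-1}\|\nabla\tilde b\|^2_{L^\infty(\D)} .
\]
Since $\tilde b$ does not depend on $K$, interpolation shows that $R\,\mathbf 1_{\{k=K\}}\to0$ in $L^5(\T)$ as $K\to\infty$. By \cref{eq:k},
\[
|I_2|\le\|v\|_{L^\infty}\|\sigma\|_{L^{5/4}}\|R\,\mathbf 1_{\{k=K\}}\|_{L^5}\to0 .
\]
Next, \cref{eq:frozen} and $Y\ge0$ give, uniformly in $K$,
\[
I_1\le\int_\T Y\big(F_*|\sigma v|-b\,\sigma v\big)\le C\,\big\|F_*|\sigma v|-b\,\sigma v\big\|_{L^{5/4}(\T)} .
\]
After letting $K\to\infty$, we let $b$ run through smooth functions with $|b|\le F_*$ that converge a.e.~on $\T$ to $F_*\operatorname{sign}(\sigma v)$. The last norm tends to zero by dominated convergence, and \cref{eq:weighted} follows.
\end{proof}

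\begin{remark}[The role of multiplier regularity]
The weights are bounded in $L^{12}$, but we have no uniform bound in $L^\infty$ or $H^{1/2}$. Step 4 therefore needs $\sigma\in L^q$ with $q>1$. As in \cite[Sec.~7]{papadopoulos2026}, it is the integrability of the multiplier that lets the frozen problem be used in function space.
\end{remark}

\subsection{Uniqueness and stability}

\begin{proof}[Proof of \cref{th:frozen}]
Suppose the claim fails. \Cref{def:frozen} is invariant under scaling of $(U,\tau,\sigma,r)$. Hence there are $(1/j)$-frozen states $U_j$ with $\|U_j\|_s=1$ and residuals $r_j\to0$ in $L^2(\T)^2$. Let $\delta_j\to0$ be the corresponding values of $\delta$. Along a subsequence, $U_j\rightharpoonup U$ in $H^s(\T)^2$. Then $\nabla U_j\to\nabla U$ pointwise in $\D$, and $\ell(U_j,U_j)\to\ell(U,U)$ by \cref{lem:bulk}. \Cref{prop:weighted} gives
\begin{align}
\limsup_{j\to\infty}\int_\D\omega_{\delta_j}\,e(U_j)\le-\ell(U,U).
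\label{eq:limsup}
\end{align}
Since $\omega_{\delta_j}\to1$ pointwise in $\D$, Fatou's lemma yields $\int_\D e(U)+\ell(U,U)\le0$. In particular $U\in H^1(\D)^2$, and \cref{eq:bulk} shows that $\langle\Lambda U,U\rangle\le0$. By \cref{lem:circle}(i), $U=0$.

It follows that $U_j\to0$ in $L^2(\T)^2$, and that the integrals in \cref{eq:limsup} tend to zero. Once $\delta_j\le1-2s$, we have $\omega_{\delta_j}\ge c\,(1-|\zeta|)^{1-2s}$. So \cref{eq:Hs} gives $\|U_j\|_s\to0$, a contradiction.
\end{proof}

\begin{proof}[Proof of \cref{th:main}]
Set $F_0\coloneqq\min\{F_1,F_2\}$. Existence is shown in \Cref{sec:existence}. Given any two solutions, \cref{lem:difference} provides an $F_0$-frozen state, which is also $F_2$-frozen. By \cref{th:frozen},
\[
\|U\|_s\le C\|r\|_{L^2(\T)}\quad\text{and}\quad\|(\tau,\sigma)\|_{H^{s-1}(\T)}=\|\Lambda U-r\|_{H^{s-1}(\T)}\le C\|r\|_{L^2(\T)} .
\]
The bound on $r$ and the formulas for $U$ in \cref{lem:difference} now give \cref{eq:stability}. If the data coincide, then $p^+=p^-$ and $\lambda^+=\lambda^-$. Hence $u^+=u^-$ in $\Omega$ by \cref{eq:equilibrium}.
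\end{proof}

\section{Conclusions}
\label{sec:conclusions}

A planar elastic body that is smooth near its contact arc, and clamped away from it, has a positive friction threshold below which the Coulomb problem is well-posed. One threshold serves all $L^2$ loads, all $H^{3/2}$ gaps, and all steps of a time discretization. The proof has parallels with the function-space view of active set methods in \cite{papadopoulos2026}. \Cref{th:regularity} gives the active sets a pointwise meaning, and the identity \cref{eq:identity} replaces the energy identity that friction destroys. As a by-product, \cref{th:frozen} is an a priori estimate for the linear step \cref{eq:step} that is uniform over all measurable open, sticking, and slipping sets.

The result has limits. The threshold comes from a compactness argument and is not explicit. The estimate \cref{eq:stability} holds for each $s<1/2$, with a threshold that depends on $s$, and we have not proved Lipschitz dependence in the energy norm. Contact arcs that end at a corner or touch $\Gamma_D$ are not covered. The weight is built from conjugate harmonic functions, so the argument is restricted to two dimensions. Finally, the weighted test function is not a finite element function, and we make no claim about uniqueness for discretizations.

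\appendix
\section{Existence}
\label{sec:existence}

Existence is known in closely related settings \cite{eck2005,ballard2023}. For completeness we derive it under our hypotheses, for $\sup_SF\le F_1$, by the penalty approach of \cite{eck1998}. We use the notation of \Cref{sec:regularity}. The space $H^{1/2}(S)$ embeds compactly in $L^2(\mathrm d\theta)$, and measures with a density in $L^2(\mathrm d\theta)$ belong to $H_S^{-1/2}$.

Fix $\eta>0$ and $t\in[0,1]$. For $(y_t,y_n)\in L^2(\mathrm d\theta)^2$ define
\[
p\coloneqq\frac t\eta\Big(\frac{y_n-\varphi}{\alpha}\Big)_+\mathrm d\theta,\qquad\lambda\coloneqq\frac{y_t-\psi}{\sqrt{(y_t-\psi)^2+\eta^2}}\,Fp .
\]
Let $u$ solve \cref{eq:equilibrium} with these multipliers. The map $(t,y)\mapsto u|_S$ is continuous and compact into $L^2(\mathrm d\theta)^2$, and it is constant at $t=0$. Choose $u^*\in V$ with trace $(\psi,\varphi)$ on $S$. At a fixed point, $\langle p,u_n-\varphi\rangle\ge0$ and $\langle\lambda,u_t-\psi\rangle\ge0$. Therefore $a(u,u-u^*)\le(f,u-u^*)$, which bounds $u$ in $V$ independently of $t$ and $\eta$. The Leray--Schauder theorem yields a fixed point $(u^\eta,p^\eta,\lambda^\eta)$ for $t=1$. By \cref{eq:equilibrium}, its multipliers are bounded in $H^{-1/2}_S$ uniformly in $\eta$.

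With $g=(u_n^\eta-\varphi)/\alpha$ we have $p^\eta=\eta^{-1}g_+\dd\theta$, and
\[
\int_0^\pi g_+(g-\Pi_\epsilon g)\dd\theta\ge\int_0^\pi g_+(g_+-\Pi_\epsilon g_+)\dd\theta\ge0 .
\]
So \cref{eq:sign} holds, and \cref{th:regularity} bounds the densities of $p^\eta$ and $\lambda^\eta$ in $L^2(\mathrm d\theta)$. Along a sequence $\eta\to0$ these densities converge weakly, $u^\eta$ converges weakly in $V$, and its trace converges strongly in $L^2(\mathrm d\theta)^2$. The limit $(u,p,\lambda)$ satisfies \cref{eq:equilibrium}, $p\ge0$, and $|\lambda|\le Fp$.

Since $\|g_+\|_{L^2(\mathrm d\theta)}=O(\eta)$, we have $u_n\le\varphi$. Passing to the limit in $\langle p^\eta,u_n^\eta-\varphi\rangle\ge0$ then gives \cref{eq:signorini}. Finally,
\[
\langle\lambda^\eta,u_t^\eta-\psi\rangle\ge\int F\,\big(|u_t^\eta-\psi|-\eta\big)\dd p^\eta .
\]
In the limit, $\langle\lambda,u_t-\psi\rangle\ge\int F|u_t-\psi|\dd p$, which implies \cref{eq:friction}.

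\end{document}
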